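\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Hy}{\mathbf{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\prt}{\partial}
\newcommand{\smin}{\setminus}
\newcommand{\innp}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dvg}{div}

\begin{document}

\title{Singular sets of maximal dimension for area minimizers\\ in arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The singular set of an area-minimizing hypersurface in an $n$--manifold has dimension at most $n-8$. We show that for every $n\ge 9$ this bound is attained in closed hyperbolic manifolds. Every closed arithmetic hyperbolic $n$--manifold of simplest type has a finite cover containing a homology class whose area minimizer is unique and has a singular set of dimension $n-8$. The same holds for isoperimetric regions.

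The proof combines a uniqueness theorem near the cylinder over the Simons cone with the virtual retraction property of convex cocompact subgroups.
\end{abstract}

\section{Introduction}

\subsection{Main results}

How singular can an area-minimizing hypersurface be? Each codimension one homology class of a closed oriented Riemannian $n$--manifold contains a cycle of least area \cite{FF}, which is smooth outside a closed set of Hausdorff dimension at most $n-8$ \cite{Fed}. The same bound holds for the boundary of an isoperimetric region \cite{GMT}. In Euclidean space it is attained by the product of the Simons cone with $\R^{n-8}$ \cite{BDG}.

In closed manifolds, singular homological minimizers were constructed by N.~Smale \cite{Sm1,Sm2}, and singular isoperimetric regions by Niu \cite{Niu} and by Marshall-Stevens and Niu \cite{MN}. For fractal singular sets see Simon \cite{Si4} and Liu \cite{Liu}. These constructions build a $C^\infty$ metric to fit the singular hypersurface, and Niu \cite[Remark 1.2]{Niu} asks whether his $8$--dimensional example has an analytic counterpart. In the other direction, minimizers are smooth for generic metrics when $n\le 11$ (see \cite{CMSW} and its references). Neither line of work addresses a metric that is prescribed in advance.

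\begin{question}\label{Q}
Is the bound $n-8$ attained in a closed hyperbolic $n$--manifold
\begin{itemize}
\item[\rm(a)] by a homologically area-minimizing hypersurface?
\item[\rm(b)] by the boundary of an isoperimetric region?
\end{itemize}
\end{question}

By Mostow rigidity there is now no metric to adjust. The familiar closed hypersurfaces in these manifolds are totally geodesic \cite{Mil} or nearly so \cite{HJ}, and we have found no singular minimizer among them in the literature. We answer both parts of the question in all dimensions where the bound is positive (see \S2 for definitions).

\begin{thm}\label{T:Main}
Let $n\ge 9$ and let $M_0$ be a closed arithmetic hyperbolic $n$--manifold of simplest type. There is an oriented finite cover $M$ of $M_0$ and a class in $H_{n-1}(M;\Z)$ with a unique area-minimizing cycle $\Sigma$, whose singular set has positive $(n-8)$--dimensional Hausdorff measure. Moreover, $\Sigma$ is the unique minimizer in its class modulo $2$.
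\end{thm}

\begin{thm}\label{T:Iso}
The cover $M$ can be chosen to have a double cover with exactly two isoperimetric regions of half the total volume. They are complementary, and the singular set of their common boundary has Hausdorff dimension $n-8$.
\end{thm}

Manifolds of simplest type exist in every dimension, and when $n$ is even every arithmetic manifold is of simplest type.

The singularities are forced by a symmetry. A minimizer that is close to the Simons cylinder, and whose two sides are exchanged by a suitable involution, must be singular for reasons of degree. A minimizer inherits such a symmetry if it is unique, so the work lies in proving uniqueness. We start from the boundary values at infinity of the cylinder, and cut thin grooves in them until they are made of one round sphere and disjoint convex cells. Such boundary values can be closed up inside an arithmetic lattice. The grooves are arranged so that at every place and scale one sees either the cylinder or a polyhedral model that satisfies a maximum principle. Uniqueness then follows by compactness, and subgroup separability carries the result to a closed manifold.

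We fix notation in \S2. The polyhedral models are treated in \S3 and the cylinder in \S4. The boundary values are constructed in \S5 and closed up in \S6. Theorems \ref{T:Main} and \ref{T:Iso} are proved in \S7.

\section{Preliminary material}

This section collects the notation and the standard results that we use. We pass to subsequences without comment.

\subsection{Coordinates}

Let $\Hy$ be hyperbolic $n$--space and $S$ its sphere at infinity, and put $m=n-8$. We use hyperboloid coordinates $(x_0,a,b,y)\in\R\times\R^4\times\R^4\times\R^m$, with base point $o=(1,0,0,0)$. The letters $(a,b,y)$ also denote the corresponding coordinates in the ball model and the normal coordinates at $o$. Let $\tau$ be the involution $b\mapsto -b$, and set
\[ \Pi=\{b=0\},\qquad Z=\{a=b=0\},\qquad \Cyl=\{\innp{a,b}>0\}. \]
The boundary of $\Cyl$ is the \emph{Simons cylinder}, with \emph{axis} $Z$. A set $E$ is \emph{odd} if $\tau E$ is its complement.

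\subsection{Minimizers}

A \emph{minimizer} is a subset of $\Hy$, taken up to null sets, that minimizes perimeter under compactly supported changes. The empty set and $\Hy$ are allowed. We use the following facts (see \cite{Si1}, and \cite{Si2} for (M3)).

\begin{itemize}
\item[(M1)] Minimizers form a compact set in $L^1_{\rm loc}$. Under convergence, the sets, their complements and their boundaries converge locally in the Hausdorff sense, and smoothly near regular points of the limit. A unit ball centred in a minimizer meets it in volume at least $c(n)>0$.
\item[(M2)] The boundary is regular wherever it is a Lipschitz graph or touches a smooth hypersurface from one side. Each of its components is noncompact, has connected regular part, and bounds a minimizer.
\item[(M3)] If $F\subset E$ are minimizers, then components of $\prt F$ and $\prt E$ that meet are equal.
\item[(M4)] If $E,F$ are minimizers and $F\smin E$ is bounded, then $F\subset E$.
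\end{itemize}
For (M4), submodularity of perimeter shows that $F\cap E$ is a minimizer, and it equals $F$ by (M2) and (M3).

The Jacobi operator of a minimal hypersurface is $L=\Delta+|\mathrm{II}|^2-(n-1)$. If two minimal graphs converge smoothly to the hypersurface, their difference solves a linear elliptic equation whose coefficients converge to those of $L$.

\subsection{Boundary data}

A \emph{datum} is a pair $A=(A^+,A^-)$ of disjoint open subsets of $S$. We put $\prt A=S\smin(A^+\cup A^-)$. An open set $U$ determines the datum $(\operatorname{int}\overline U,\,S\smin\overline U)$. The data $(S,\emptyset)$ and $(\emptyset,S)$ are \emph{trivial}, and $A$ is \emph{odd} if $\tau A^+=A^-$.

A minimizer $E$ is a \emph{supersolution} of $A$ if the closure of $\Hy\smin E$ in $\Hy\cup S$ misses $A^+$. By (M4), this says that $E$ contains the half-space over every closed round ball in $A^+$. A minimizer is a \emph{subsolution} if its closure misses $A^-$, and a \emph{solution} if it is both. Solutions exist: minimize in larger and larger balls, using half-spaces as barriers, as in \cite{And}.

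We write $A_k\to A$ if there is a closed set $Y$, contained in countably many smooth hypersurfaces of $S$, such that each compact subset of $A^\pm\smin Y$ lies in $A_k^\pm$ for large $k$. The set $Y$ allows for grooves whose width tends to zero.

\begin{lemma}\label{L:Limit}
If $A_k\to A$, then a limit of supersolutions of the $A_k$ is a supersolution of $A$. The same holds for subsolutions.
\end{lemma}

\begin{proof}
Let $E$ be the limit, and let $Y'$ be the set of points of $A^+$ in the closure of $\Hy\smin E$. The characterization by half-spaces gives $Y'\subset Y$. If $Y'\ne\emptyset$, then by Baire's theorem it lies, near one of its points $\xi$, in a single smooth hypersurface. Near $\xi$, consider round balls of a fixed small radius tangent to this hypersurface on either side. By (M4), $E$ contains the half-spaces over them. So in the upper half-space model, the points of $\Hy\smin E$ near $\xi$ at height $t$ lie within horizontal distance $O(t^2)$ of the hypersurface. This contradicts the volume bound in (M1).
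\end{proof}

In particular, a component of the boundary of a minimizer has at least two ideal points.

\subsection{Peaks}

For minimizers $E,F$ put $g(x)=\vol((F\smin E)\cap B_1(x))$. A \emph{peak} of the pair $(E,F)$ is a point $x$ with $g(x)\ge\frac12\sup g>0$. Since $g$ is bounded, a pair has a peak unless $F\subset E$.

An \emph{odd pair} is a pair of minimizers $E\subset F$ with $F=\Hy\smin\tau E$. We call $F\smin E$ its \emph{gap}. An odd datum $A$ is \emph{stable} if there is no sequence of odd pairs $(E_k,F_k)$, with peaks in a fixed bounded set, such that $E_k$ and $F_k$ converge to solutions of $A$.

\subsection{Arithmetic lattices}

Let $K\ne\mathbf Q$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a diagonal quadratic form over $\mathcal O$ of signature $(n,1)$ whose nontrivial Galois conjugates are definite. The group $\Ga=\mathrm O^+(q,\mathcal O)$ is a cocompact lattice. A closed hyperbolic $n$--manifold, $n\ge4$, is \emph{arithmetic of simplest type} if its group is commensurable with such a $\Ga$, up to conjugacy.

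We fix $\Ga$ for $M_0$, and take the coordinates of \S2.1 to be real multiples of the diagonal coordinates of $q$. Then $\tau\in\Ga$. We also fix a torsion-free, orientation-preserving normal subgroup $\Ga_0$ of finite index in $\Ga$ that is contained in $\pi_1(M_0)$. Let $\Ga(N)$ be the principal congruence subgroup of level $N$.

\begin{lemma}\label{L:Cong}
Let $e_1,\dots,e_s\in\mathcal O^{n+1}$ have positive norm and let $R>0$. For large $N$, the vectors of $\bigcup_i\Ga(N)e_i$ whose orthogonal hyperplanes meet a given ball of radius $R$ form a family isometric to a subfamily of $e_1,\dots,e_s$.
\end{lemma}

\begin{proof}
Let $v=\gamma e_i$ and $v'=\gamma'e_j$ be two such vectors. Then $q(v,v')-q(e_i,e_j)$ lies in $N\mathcal O$ and is bounded at every real place, independently of $N$. So it vanishes for large $N$. As $q$ is anisotropic over $K$, equal Gram matrices imply equal linear relations. In particular $v=v'$ if $i=j$.
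\end{proof}

The following is due to Bergeron, Haglund and Wise \cite{BHW}.

\begin{thm}\label{T:BHW}
Every convex cocompact subgroup of $\Ga_0$ is a retract of a subgroup of finite index. In particular, it is an intersection of subgroups of finite index.
\end{thm}

\section{Polyhedral boundary data}

Here we prove a strong form of uniqueness for the data that will appear at small scales. Call a datum $A$ \emph{regular} if:
\begin{itemize}
\item[(R1)] every subsolution is contained in every supersolution, so that there is a unique solution $E_A$;
\item[(R2)] $\prt E_A$ is smooth, with bounded second fundamental form;
\item[(R3)] every bounded function $w\ge0$ on $\prt E_A$ with $Lw\ge0$ weakly is zero.
\end{itemize}
These conditions are unaffected by exchanging $A^+$ and $A^-$.

Write $S=\R^{n-1}\cup\{\infty\}$. A datum is \emph{coherent} if it is trivial or if, in some such coordinate, $A^+$ is star-shaped about $0$ and is a union of chambers of finitely many round spheres, all enclosing $0$. It is then star-shaped about all points near $0$. The ideal trace of a convex polyhedral cone in $\Hy$ is coherent: send an interior direction to $0$ and its antipode to $\infty$.

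We need three kinds of \emph{affine models} in $\R^{n-1}$.
\begin{itemize}
\item[(I)] A \emph{monotone polyhedron} is a union $P$ of chambers of finitely many affine hyperplanes such that $P+v\subset P$ for all $v$ in some open cone. It is coherent, as one sees by sending $Rv$ to $0$ and $-Rv$ to $\infty$, for generic $v$ in the cone and large $R$.
\item[(II)] A \emph{grooved cone} is $P\cap\{|\ell_1|>1,\dots,|\ell_s|>1\}$, where the $\ell_i$ are nonzero linear forms and $P$ is a monotone union of chambers of their kernels.
\item[(III)] A \emph{double groove} is $\{\ell_1>0,\ |\ell_2|>1\}\cup\{0<\ell_2<1\}$, where $\ell_1,\ell_2$ are independent linear forms.
\end{itemize}
We include the translates and complements of these sets, so the class of affine models is invariant under affine maps.

\begin{thm}\label{T:Regular}
Coherent data and affine models are regular. Any sequence of images of an affine model under similarities subconverges to an affine model.
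\end{thm}

We first record two lemmas. The first explains the purpose of regularity.

\begin{lemma}\label{L:NoPeak}
Suppose that minimizers $E_k$ and $F_k$ converge to a supersolution $E$ and a subsolution $F$ of a regular datum $A$. Then for large $k$ the pair $(E_k,F_k)$ has no peak in a given bounded set.
\end{lemma}

\begin{proof}
We have $F\subset E_A\subset E$. By (M1) and (M3), the sets $F_k\smin E_k$ accumulate only on a union $\Sigma$ of components common to $\prt F$, $\prt E_A$ and $\prt E$. Over compact parts of $\Sigma$, the boundaries of $F_k$ and $E_k$ are graphs of functions $u_k,v_k\to0$ in the outward direction. Suppose there are bounded peaks, and put $w_k=(u_k-v_k)_+/\sup g_k$. These are subsolutions of equations that converge to $Lw=0$, and their integrals over unit balls are bounded. So they are locally bounded in $L^\infty$ and in $H^1$, and they converge in $L^2_{\rm loc}$ to some $w\ge0$ with $Lw\ge0$. The peaks show that $w\neq0$. By (R2) and the mean value inequality, $w$ is bounded. This contradicts (R3).
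\end{proof}

\begin{lemma}\label{L:Growth}
Let $E$ be a solution of $A$ whose boundary is smooth with bounded second fundamental form. Let $X$ be a Killing field whose normal component $\psi$ on $\prt E$ is nonnegative. Suppose that near $\xi\in\prt A$, the set $\prt A$ lies in finitely many round spheres through $\xi$ that are transverse to $X(\xi)$. Then $\psi(x)\to\infty$ as $x\to\xi$ in $\prt E$.
\end{lemma}

\begin{proof}
Let $x_k\to\xi$ in $\prt E$, with $\xi\in\R^{n-1}$. Then $|X(x_k)|\to\infty$. Move $x_k$ to a fixed point by similarities. The fields $X/|X(x_k)|$ converge to a translation field $v$. The hypersurfaces converge smoothly to one whose finite ideal points lie in finitely many affine hyperplanes transverse to $v$. If $\psi(x_k)/|X(x_k)|\to0$, the normal component of $v$ is a nonnegative Jacobi field with a zero. Then a component of the limit is invariant under $v$. It has a finite ideal point, hence a whole line of them parallel to $v$, which is impossible.
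\end{proof}

\subsection{Coherent data}

The argument in this case is the familiar one for star-shaped boundaries (compare \cite{HL}). Let $A$ be coherent and nontrivial, and let $\vp_t$ be dilation by $e^t$ about a point near $0$. For $t>0$ the set $\vp_tA^+$ contains the closure of $A^+$. So for a subsolution $F$ and a supersolution $E$, the set $F\smin\vp_tE$ is bounded, and $F\subset\vp_tE$ by (M4). Letting $t\to0$ gives (R1).

The generators of these dilations span an open cone at each point of $\Hy$, and $E_A$ is monotone under all of them. So $\prt E_A$ is locally a Lipschitz graph, and hence smooth. If we recentre at points tending to $S$, the data converge to a monotone polyhedron, whose solution is again smooth. By (M1) the second fundamental form is bounded.

By Lemma \ref{L:Growth}, the Jacobi field $\psi\ge0$ of a dilation tends to infinity at infinity, so it is positive. If $w\neq0$ is as in (R3), then $w/\psi$ attains its supremum. By the strong maximum principle, $w$ is then a positive multiple of $\psi$ on some component, which contradicts boundedness.

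\subsection{Grooved cones and double grooves}

We treat (II) by induction on $s$, and then (III). The case $s=0$ is (I). Let $T$ be the group of translations along the common kernel of the $\ell_i$.

\medskip\noindent\textbf{Limits.}\quad
Apply the similarities $z\mapsto(z-z_k)/h_k$, and suppose that the points $(z_k,h_k)\in\Hy$ leave every set $T\cdot B$ with $B$ compact. In case (II) there are three possibilities.
\begin{itemize}
\item If $h_k\to0$, the limit is empty or an intersection of half-spaces. The faces that survive satisfy $\pm\ell_i(z_k)\to1$, so one vector points inward across all of them, and the limit is of type (I).
\item If $h_k\to\infty$, the grooves disappear. The limit is a limit of translates of $P$, and is of type (I).
\item Otherwise some $\ell_i(z_k)$ is unbounded, and the limit is a grooved cone with fewer forms.
\end{itemize}
In case (III) the limit is trivial, a half-space, a wedge or a slab, or the complement of one of these. The complement of a slab is of type (II). This proves the second assertion of Theorem \ref{T:Regular}, and by induction all these limits are regular. By Lemmas \ref{L:Limit} and \ref{L:NoPeak}, there is a compact set $B$ such that $T\cdot B$ contains every peak of every pair formed by a supersolution and a subsolution.

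\medskip\noindent\textbf{A flow.}\quad
In case (II), let $\vp_t$ be dilation by $e^t$ and put $\Theta=\{\infty\}$. In case (III), let $\vp_t$ be a translation that fixes $\ell_2$ and increases $\ell_1$ by $t$, and put
\[ \Theta=\{\infty\}\cup\{\ell_2=0\}\cup\{\ell_2=1,\ \ell_1\le0\}\cup\{\ell_2=-1,\ \ell_1\ge0\}. \]
For $t>0$ we have $\vp_tA^+\subset A^+$ and $\overline{\vp_tA^+}\smin A^+\subset\Theta$. At the points of $\prt A\smin\Theta$ the flow is transverse to the faces. We claim:
\begin{equation}\label{E:Theta}
\text{if $E$ is a supersolution, every component of $\prt E$ has an ideal point outside $\Theta$.}
\end{equation}
In case (II) this is clear. In case (III), $S\smin\Theta$ has two components. By (M2), Lemma \ref{L:Limit} and \S3.1, an offending component would be the hyperplane over $\{\ell_2=0\}$. This hyperplane would persist in the boundary of a blow-down of $E$. But such a blow-down contains the half-space over $\{\ell_1>0\}$.

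\medskip\noindent\textbf{Proof of (R1).}\quad
Let $t_0$ be the supremum of the $t\geq0$ for which $\vp_tF\not\subset E$ for some subsolution $F$ and supersolution $E$, and suppose that $t_0>0$. Choose $t_k\to t_0$ and such pairs $(E_k,\vp_{t_k}F_k)$. The second member is again a subsolution, so after translating by $T$ we may assume that each pair has a peak in $B$. Let $(E,F')$ be the limit.

We have $F'\subset E$. If $t_0<\infty$, this follows from the definition of $t_0$. If $t_0=\infty$, then $F'$ is empty in case (II), and in case (III) we apply (R1) for the slab $\{0<\ell_2<1\}$. The peaks force $\prt F'$ and $\prt E$ to meet, so by (M3) they share a component. Its ideal points lie outside $A^+$, and in the closure of $\vp_{t_0}A^+$ or of the slab. So they lie in $\Theta$, contrary to \eqref{E:Theta}. Hence $\vp_tF\subset E$ for all $t>0$, and (R1) follows.

\medskip\noindent\textbf{Proof of (R2).}\quad
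The solution $E_A$ is $T$--invariant. In case (III), $\dim T=n-3$, so the singular set is empty. In case (II), $E_A$ is monotone under dilation about any point $c$ with all $|\ell_i(c)|<1$, so its boundary is smooth as in \S3.1. The second fundamental form is bounded because all the limits are regular.

\medskip\noindent\textbf{Proof of (R3).}\quad
Let $\psi\ge0$ be the Jacobi field of the flow. It is $T$--invariant. By \eqref{E:Theta} and Lemma \ref{L:Growth}, it is unbounded, and therefore positive, on every component. Let $\mathcal W$ be the set of $w$ with $0\le w\le1$ and $Lw\ge0$. There is a compact set $B'$ such that each nonzero $w\in\mathcal W$ exceeds $\frac12\sup w$ only in $T\cdot B'$. Otherwise normalizing and recentring would contradict (R3) for one of the limits.

Since $(w-t\psi)_+\in\mathcal W$, it follows that $w\le t\psi$ everywhere as soon as this holds on $T\cdot B'$. So there is a least $t_0\geq0$ with $w\le t_0\psi$ for all $w\in\mathcal W$. If $t_0>0$, there are $w_k\in\mathcal W$ for which the nonnegative supersolutions $t_0\psi-w_k$ have infimum tending to $0$ on $B'$. By the weak Harnack inequality, $w_k\to t_0\psi$ in $L^1_{\rm loc}$ on some component. Then $\psi$ is bounded there, a contradiction. So $t_0=0$, and Theorem \ref{T:Regular} is proved. \qed

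\section{Stability of the Simons cylinder}

Let $A_0$ be the ideal trace of $\Cyl$. This section is devoted to the following theorem.

\begin{thm}\label{T:Cyl}\mbox{}
\begin{itemize}
\item[\rm(a)] The set $\Cyl$ is the only solution of $A_0$.
\item[\rm(b)] There is an open neighbourhood $\mathcal U$ of $\Cyl$ in $L^1_{\rm loc}$ such that the boundary of every odd minimizer in $\mathcal U$ has a singular set of positive $m$--dimensional measure.
\item[\rm(c)] The datum $A_0$ is stable.
\end{itemize}
\end{thm}

We use a variant of the barrier of De Philippis and Paolini \cite{DP}. On Euclidean space put $r^2=|a|^2+|b|^2$ and $f=2\innp{a,b}r^{3/2}$. Write $|a+b|=\sqrt2\,r\cos\phi$, $c=\cos2\phi$ and $\sigma=\sin2\phi$. Then $f=r^{7/2}c$ and $|\nabla f|=r^{5/2}\omega$, where $\omega^2=\frac{49}{4}c^2+4\sigma^2$. The volume form is proportional to $r^7\sigma^3\,dr\,d\phi$, and so
\begin{equation}\label{E:Barrier}
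\dvg\frac{\nabla f}{|\nabla f|}=\frac{c}{r\omega^3}\Bigl(\frac{17}{2}\omega^2-33\sigma^2\Bigr)=\kappa\,\frac{f}{r^{9/2}},
\end{equation}
where $\kappa$ lies between two positive constants.

A \emph{chart of scale $s$} is a system of normal coordinates $(a,b,y)$, centred at a point of $\Pi$ and divided by $s$, in which $\tau$ has its standard form. The rescaled metric is Euclidean up to $O(s^2)$. Given an odd pair $(E,F)$ and a chart, let $G$ be the rescaled volume of the gap in the unit ball, and put
\[ e=s+\sup_{\prt E\cap B_1}|f|. \]
If $e$ and $G$ are small, then $E$ and $F$ are both close to $\Cyl$ or both close to its complement.

The proof of (c) rests on two lemmas. The first is an excess decay estimate in the manner of Simon \cite{Si3}. The use of barriers to prevent concentration at the axis follows Edelen and Spolaor \cite{ES} and Sz\'ekelyhidi \cite{Sz}.

\begin{lemma}\label{L:Decay}
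There are $\theta\in(0,\frac14)$, $\eps>0$ and $C$ with the following property. Suppose that a chart of scale $s$ has $e+G\le\eps$, and let $y_0$ be a point of its axis with $|y_0|\le\frac12$. Then there is a chart of scale $\theta s$ with
\[ e'\le\tfrac12e+CG, \]
whose centre and frame are within $Ce$ of $y_0$ and of the old frame, as measured in the old chart.
\end{lemma}

\begin{lemma}\label{L:Gap}
There is a constant $C$ such that, for every odd pair sufficiently close to $(\Cyl,\Cyl)$, every $x\in\Pi\cap B_{1/2}(o)$ and every $s\le\frac12$,
\[ \vol((F\smin E)\cap B_s(x))\le Cs^{\,n-15/4}\vol((F\smin E)\cap B_3(o)). \]
\end{lemma}

We deduce the theorem first.

\begin{proof}[Proof of Theorem \ref{T:Cyl}]
(a) Regard $f$ as a function on the closed Poincar\'e ball. It vanishes on $\prt A_0$. Passing from the Euclidean to the hyperbolic metric adds to \eqref{E:Barrier} a positive multiple of $\innp{z,\nabla f(z)}=\frac72f(z)$. So $\{f\le t\}$ and $\{f\ge-t\}$ are strictly mean convex for $t>0$. Hence on the boundary of a solution, $f$ has neither a positive maximum nor a negative minimum, and the solution is $\Cyl$.

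(b) If $E$ is odd, then $\Pi\subset\prt E$. At a regular point of $\Pi$ the inward unit normal is reversed by $\tau$, so it lies in the unit sphere of the $b$--space. Fix $y_0$ with $|y_0|\le1$. If $E$ is close to $\Cyl$, then on the boundary of the ball $\{|a|\le1,\ b=0,\ y=y_0\}$ this normal is close to $a/|a|$, and so has degree one. Therefore the ball contains a singular point. So the singular set projects onto the unit ball of $\R^m$.

(c) Suppose that odd pairs $(E_k,F_k)$ with bounded peaks converge to $(\Cyl,\Cyl)$. Now let $r$ denote the hyperbolic distance to $Z$. By Harnack's inequality, the heights of the gaps, divided by $\sup g_k$, converge on $\prt\Cyl\smin Z$ to a Jacobi field $u\ge0$. It is bounded on $\{r\ge1\}$. Lemma \ref{L:Gap} applies at every point of $Z$, and gives $u\le Cr^{-11/4}$ on $\{r\le1\}$.

A compact part of $\{r\le r_0\}$ is covered by $O(r_0^{-m})$ balls of radius $2r_0$ centred on $Z$. By the same lemma it contains gap volume $O(r_0^{17/4}\sup g_k)$. Because of the peaks, it follows that $u\ne0$.

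On functions of $r$ the Jacobi operator is
\[ \prt_r^2+(6\coth r+m\tanh r)\prt_r+6\sinh^{-2}r-(7+m). \]
For $\chi=\cosh^4r/\sinh^3r$ this gives $L\chi=-(12+4m)\chi/\cosh^2r<0$. The ratio $u/\chi$ tends to zero uniformly as $r\to0$ and as $r\to\infty$. After translating along $Z$ and taking a limit, it attains a positive maximum. This is impossible.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{L:Decay}]
We fix $\theta$ and the bound for the change of frame below, and argue by contradiction. Take counterexamples with $e_k+G_k\to0$ and with $k$ as the coefficient of $G$. The chart centred at $y_0$ with unchanged frame has $e'\le C_\theta e_k$, so $G_k=o(e_k)$.

Away from the axis, $\prt E_k$ is a graph over the Euclidean cylinder. The graph functions, divided by $e_k$, converge to a solution $u$ of
\[ \prt_r^2u+\frac6r\prt_ru+\frac1{r^2}(\Delta_{S^3\times S^3}+6)u+\Delta_yu=0,\qquad |u|\le Cr^{-5/2}. \]
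Since $G_k=o(e_k)$, we have $u\circ\tau=-u$.

\medskip\noindent\emph{The linear estimate.}
The eigenvalues of the link are $0,6,12,16,\dots$. The component of $u$ with eigenvalue $0$ vanishes because $u$ is odd. A coefficient of $u$ with eigenvalue $6$ is a harmonic function on $\R^7\times\R^m$, radial in the first factor. A coefficient with eigenvalue $12$ is $r$ times such a function on $\R^9\times\R^m$. By the bound on $u$, the singularities at $r=0$ are removable. Up to a quadratic error at $y_0$, these components are therefore affine in $y$ and a constant times $r$, respectively. These leading terms are the Jacobi fields of translations and rotations. Their sum $u_0$ is odd, so it comes from a Killing field that commutes with $\tau$, of size bounded by a dimensional constant.

Let $U(r,y)$ be the $L^2$ norm on the link of the remaining components. It is a subsolution of $\prt_r^2+\frac6r\prt_r+\Delta_y-\frac{10}{r^2}$. Put $d=(|y|-\frac58)_+$. For $C_2$ large compared with $C_1$, and any $\delta>0$, the function
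\[ C_1d^4r^{-5/2}+C_2r^{3/2}+\delta r^{-3} \]
is a supersolution. For suitable $C_1,C_2$ it dominates $U$ near the boundary of $\{0<r<\frac14,\ |y|<\frac34\}$. Letting $\delta\to0$ gives $U\le Cr^{3/2}$ for $|y|\le\frac58$. With elliptic estimates, we obtain near $y_0$
\[ |u-u_0|\le C(r+|y-y_0|)^{3/2}. \]

\noindent\emph{The axis.}
Move the chart by $e_k$ times the Killing field, and take $y_0$ as its origin. In the new coordinates we still have $|f|\le Ce_k$ on $\prt E_k$ near the origin. For any fixed $r_0>0$ and large $k$, the linear estimate gives $|f|\le C\theta^4e_k$ on $\prt E_k\cap\{r_0\le r\le\theta,\ |y|\le2\theta\}$. These constants do not depend on $\theta$ or $r_0$.

Let $h(y)\ge\theta^4$ be a smooth function equal to $\theta^4$ for $|y|\le\theta$ and to $1$ for $|y|\ge2\theta$. Let $\lambda_k$ be the maximum of $f/h$ on $\prt E_k\cap\{r\le r_0,\ |y|\le2\theta\}$. On the edge of this region $f/h\le Ce_k$, with $C\geq1$. If $\lambda_k>Ce_k$, then $\prt E_k$ touches the boundary of $\{f\le\lambda_kh\}$ from inside, at an interior point. There the mean curvature of that boundary is
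\[ \kappa fr^{-9/2}+O_\theta(fr^{-5/2})+O(s^2/r), \]
where the errors come from $h$ and from the metric. As $f\ge\theta^4e_k\ge\theta^4s$, this is positive when $r_0$ is small in terms of $\theta$. That contradicts the maximum principle. The same argument applies to $-f$.

Thus $|f|\le C\theta^4e_k$ on $\prt E_k\cap B_\theta$. After rescaling, $e'\le(C\theta^{1/2}+\theta)e_k$. We choose $\theta$ so that this is at most $\frac12e_k$, and have a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Gap}]
Suppose that the lemma fails along a sequence of odd pairs converging to $(\Cyl,\Cyl)$. Let $\delta_k$ be the volume of the gap in $B_3(o)$, let $V(x,s)$ be $s^{-n}$ times its volume in $B_s(x)$, and put $d(x)=1-\operatorname{dist}(o,x)$. Choose $(x_k,s_k)$ to maximize
\[ d(x)^{\,n-15/4}s^{15/4}V(x,s)\qquad(x\in\Pi,\ 0<s\le d(x)), \]
and write $d_k=d(x_k)$ and $V_k=V(x_k,s_k)$. The maximum divided by $\delta_k$ tends to infinity, so $s_k/d_k\to0$. Moreover,
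\begin{equation}\label{E:V}
V(x,s)\le CV_k(s_k/s)^{15/4}
\end{equation}
holds for $x\in\Pi\cap B_{d_k/2}(x_k)$ and $s\le d_k/2$, by maximality. It also holds for $x=x_k$ and $d_k/2\le s\le1$, because $\delta_k$ is less than the maximum.

We first note that the boundaries cannot be uniformly smooth graphs near $x_k$ at a scale $s$ much larger than $s_k$. If they were, Harnack's inequality and \eqref{E:V} would give
\[ V_k\le C(s/s_k)V(x_k,s)\le CV_k(s_k/s)^{11/4}. \]
In particular $x_k$ tends to $Z$.

Start with a chart of small fixed scale, centred at the point of $Z$ nearest to $x_k$, in which $e$ is small. Apply Lemma \ref{L:Decay} repeatedly, each time at the point of the axis nearest to $x_k$. Fix a large number $R_0$. While the scale $s$ is at least $R_0s_k$, the quantity $G$ is small by \eqref{E:V}, and so $e$ stays small. By the previous paragraph, $x_k$ then lies within $\theta/8$ of the axis, and hence in the ball of radius $\frac14$ of the next chart. So the process continues down to a scale comparable with $R_0s_k$. At the $j$th step, of scale $s$,
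\[ e\le2^{-j}e_0+CV_k(s_k/s)^{15/4}. \]

Now rescale by $s_k$ at $x_k$ and pass to a limit $(E,F)$ in $\R^n$. We obtain Euclidean charts at a geometric sequence of scales $R\to\infty$, with $e+G\le CR^{-15/4}$. On a ball of radius $R$, the cylinders of consecutive charts differ by a motion of size $O(R^{-11/4})$. These errors are summable, so the cylinders converge to a fixed one. In its coordinates $|f|\le CR^{7/2-15/4}$ on $\prt E\cap B_{R/2}$. Letting $R\to\infty$, we find that $\prt E$ lies in this cylinder, and so does $\prt F$. Since $G\to0$ as $R\to\infty$, it follows that $E=F$ is one side of the cylinder.

So $V_k\to0$, and the rescaled heights of the gaps, divided by $V_k$, converge to a Jacobi field $u\ge0$ on the Euclidean cylinder. By \eqref{E:V} we have $u\le Cr^{-11/4}$ everywhere. By \eqref{E:V} and the covering argument in the proof of Theorem \ref{T:Cyl}(c), $u\ne0$. After translating, dilating and taking a limit, $ur^{11/4}$ attains a positive maximum. But the Jacobi operator sends $r^\alpha$ to $(\alpha+2)(\alpha+3)r^{\alpha-2}$, which is negative for $\alpha=-\frac{11}4$. This is a contradiction.
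\end{proof}

\section{Cutting the boundary data into convex cells}

The aim of this section is to replace $A_0$ by a datum that can be closed up arithmetically. Call an odd datum \emph{admissible} if it is stable and all its solutions lie in $\mathcal U$. By Theorem \ref{T:Cyl}, $A_0$ is admissible.

Write $a=(a_1,a')$ and $b=(b_1,b')$, and let $W=\{a'=0,\ b=0\}$. This is a totally geodesic subspace of dimension $m+1$ that contains $Z$ as a hyperplane. Isometries of $W$ will act on $\Hy$ by fixing $a'$ and $b$, so that they commute with $\tau$. The normal exponential map identifies $S\smin\prt W$ with $W\times S^6$, where $(a',b)\in S^6$. For an open set $D$ in the hemisphere $\{b_1<0\}$, let $A(D)$ be the odd datum determined by
\[ D\cup\bigl(\{b_1>0\}\smin\tau\overline D\bigr). \]

\begin{thm}\label{T:Cells}
There are a group $\La_W<\Ga_0$ acting cocompactly on $W$, and convex polyhedral cones $Q_1,\dots,Q_p$ with apex $o$ and with walls defined over $K$, such that the following hold. The ideal traces $c_j$ of the cones have closures in $\{b_1<0\}$. The closures of the sets $\lambda c_j$, for $\lambda\in\La_W$ and $1\le j\le p$, are pairwise disjoint. The datum $A(\bigcup\lambda c_j)$ is admissible.
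\end{thm}

We shall apply the following lemma five times.

\begin{lemma}\label{L:Open}
Let $A_k$ be odd data converging to an admissible datum. Suppose that for every sequence $x_k\in\Hy$ there are, along a subsequence, isometries $\gamma_k$ with $\gamma_kx_k$ bounded and $\gamma_kA_k\to A$, where either $A$ is regular, or $A$ is stable and the $\gamma_k$ commute with $\tau$. Then $A_k$ is admissible for large $k$.
\end{lemma}

\begin{proof}
The solutions of $A_k$ lie in $\mathcal U$ for large $k$, by (M1) and Lemma \ref{L:Limit}. If $A_k$ is not stable, there are odd pairs converging to solutions of $A_k$ whose peaks converge to a point $x_k$. Take $\gamma_k$ for this sequence of points. A diagonal choice gives pairs whose images under $\gamma_k$ have bounded peaks and converge to solutions of $A$. This contradicts Lemma \ref{L:NoPeak} or the stability of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Cells}]
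In each step we construct a sequence $A_k$, check the hypothesis of Lemma \ref{L:Open}, and then fix a large $k$.

\medskip\noindent\textbf{Step 1: a periodic datum.}\quad
On $W\times S^6$ the datum $A_0$ is $\{(\sinh d)\,b_1+\innp{a',b'}>0\}$, where $d$ is the signed distance to $Z$ in $W$. The restriction of $q$ to $W$ gives a cocompact lattice in the isometry group of $W$. By Lemma \ref{L:Cong}, it has a subgroup $\La_W<\Ga_0$ of finite index under which distinct translates of $Z$ are more than $4k$ apart. Give the complementary regions alternating signs, and pass to the subgroup that preserves the signs. Let $d$ now be the signed distance to the union of the translates. Let $\eta_k$ be a smooth, odd, nondecreasing function that equals $\sinh$ on $[-k,k]$, is constant on $[k+1,\infty)$, and satisfies $\eta_k'\le C\eta_k$ on $[1,\infty)$. Put
\[ \Phi=\eta_k(d)\,b_1+\innp{a',b'},\qquad A_k=\{\Phi>0\}. \]
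The restriction of $\Phi$ to a fibre $S^6$ has a critical zero only where $d=0$ and $b_1=\pm1$, and there the derivative along $W$ is nonzero. So $\{\Phi=0\}$ is smooth. It is transverse to $\{b_1=0\}$, because $0$ is a regular value of $\innp{a',b'}$ on $S^5$.

Let $w_k$ be the projection of $x_k$ to $W$. If $d(w_k)$ is bounded, then after isometries of $W$ the data agree with $A_0$ over larger and larger balls about $w_k$. The limit is $A_0$ if $x_k$ stays near $W$, and is a half-space or trivial otherwise. If $|d(w_k)|\to\infty$, then $\Phi/|\eta_k(d)|$ converges to $\pm b_1$ in $C^1$ near $w_k$, and the limit is again a half-space or trivial. So Lemma \ref{L:Open} applies. From now on $\Phi$ and $\La_W$ are fixed.

\medskip
In the remaining steps the data are $\La_W$--invariant, and converge to the datum of the preceding step. This settles the case in which $x_k$ is bounded modulo $\La_W$. Otherwise we may assume that $x_k$ tends to a point $\xi\in W\times S^6$. The limit of the recentred data can then be computed in any smooth chart at $\xi$, since a change of chart alters it only by a linear map. By Theorem \ref{T:Regular}, it suffices to show that this limit is an affine model. That is automatic if, in a fixed chart near $\xi$, the $A_k$ are similar copies of one affine model.

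\medskip\noindent\textbf{Step 2: a double groove.}\quad
Let $D=\{\Phi>0,\ b_1<-1/k\}$. Then
\[ A(D)=\{\Phi>0,\ |b_1|>1/k\}\cup\{0<b_1<1/k\}. \]
Near a common zero of $\Phi$ and $b_1$ we can use these functions as coordinates, and we see a double groove. Elsewhere we see a slab, the complement of a slab, a half-space or a trivial datum. So $A(D)$ is admissible for large $k$. The quotient $\overline D/\La_W$ is a compact manifold with corners. From here on we change only $D$, and by symmetry we need only consider points $\xi$ with $b_1<0$.

\medskip\noindent\textbf{Step 3: small pieces.}\quad
Cover $\overline D/\La_W$ by finitely many small balls in $(W\times S^6)/\La_W$. By Sard's theorem we may assume that their boundaries and the two faces of $D$ are in general position. Let $g_i$ be defining functions for all these hypersurfaces, and remove from $D$ the sets $\{|g_i|\le1/k\}$. Locally the $g_i$ that vanish are coordinates, and we see a grooved cone. So the result is admissible for large $k$. It is the union of the $\La_W$--translates of finitely many pieces. The closure of each piece is a compact manifold with corners in $\{b_1<0\}$, and the closures of all the translates are disjoint.

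\medskip\noindent\textbf{Step 4: polyhedra.}\quad
Central projection from $o$ identifies the hemisphere $\{b_1<0\}$ with $\R^{n-1}$, in such a way that affine hyperplanes over $K$ correspond to hyperplanes through $o$ defined over $K$. Each piece is cut out, in a neighbourhood of its closure, by finitely many smooth inequalities $g_i>0$. At each point the functions that vanish have independent gradients. Replace the $g_i$ by their piecewise linear interpolants on a standard rational triangulation of mesh $1/k$, rounding the values at the vertices to rational numbers within $k^{-2}$. Extend by $\La_W$. The gradients converge uniformly, so each limit at a point $\xi$ is empty or an intersection of half-spaces with independent normals, and is of type (I). For large $k$ the datum is admissible. Each piece is now a polyhedron defined over $K$, and by the closeness of the gradients its tangent cones are monotone.

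\medskip\noindent\textbf{Step 5: convex cells.}\quad
For each piece, take affine functions $\ell_i$ over $K$ that define the hyperplanes spanned by its faces. Remove the slabs $\{|\ell_i|\le1/k\}$ from the piece, and extend by $\La_W$. Locally we see a grooved cone, so the result is admissible for large $k$. Its components are the translates of finitely many convex polytopes $c_j$ with disjoint closures. Let $Q_j$ be the cone from $o$ over $c_j$.
\end{proof}

\section{A convex cocompact example}

We now close up the faces of the cells, and obtain a singular minimizer in a manifold of infinite volume.

\begin{thm}\label{T:CC}
There are a convex cocompact subgroup $\La<\Ga_0$ of infinite index and a set $E\subset M_\infty=\Hy/\La$ with compact boundary $\Sigma$ such that:
\begin{itemize}
\item[\rm(a)] every other set that differs from $E$ in a relatively compact set has larger perimeter;
\item[\rm(b)] the singular set of $\Sigma$ has positive $m$--dimensional measure.
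\end{itemize}
\end{thm}

Let $A$ be the datum of Theorem \ref{T:Cells}. By Theorem \ref{T:BHW}, there is a decreasing sequence of finite index normal subgroups $\Ga_N$ of $\Ga$, contained in $\Ga_0\cap\Ga(N!)$, with $\bigcap\La_W\Ga_N=\La_W$. The objects below depend on $N$, and \emph{uniform} means independent of $N$ for large $N$.

\subsection{Closing up one cell}

Let $H_0=\{b_1=0\}$, and let $\La_0$ be its stabilizer in $\La_W\Ga_N$. This group contains $\La_W$, acts cocompactly on $H_0$, and is normalized by $\tau$.

For $1\le j\le p$, cut $\Hy$ along the $\Ga_N$--translates of the walls of $Q_j$. Take the chamber that agrees with $Q_j$ near $o$, and let $H_j$ be the component of its boundary through $o$. Let $\La_j<\Ga_N$ be the stabilizer of both the chamber and $H_j$. The arrangement is locally finite and $\Ga_N$ is cocompact, so $\La_j$ acts cocompactly on $H_j$. Put $H_{p+j}=\tau H_j$, $\La_{p+j}=\tau\La_j\tau$, $Q_{p+j}=\tau Q_j$ and $c_{p+j}=\tau c_j$.

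\begin{lemma}\label{L:Piece}
Let $R,\eps>0$ and $j\ge1$. For large $N$ the following hold.
\begin{itemize}
\item[\rm(a)] In each ball of radius $R$ that it meets, $H_j$ agrees with the boundary of a convex polyhedral cone, taken from a fixed finite list up to isometry. In $B_R(o)$ it agrees with $\prt Q_j$.
\item[\rm(b)] $H_j$ is uniformly quasiconvex.
\item[\rm(c)] Seen from $o$, every other point of $H_j$ lies within angle $\eps$ of $\prt c_j$.
\end{itemize}
\end{lemma}

\begin{proof}
The walls of $Q_j$ pass through one point. By Lemma \ref{L:Cong}, so do the translated walls that meet any ball of a given radius, and they form one of finitely many configurations. So in such a ball the chamber is a convex cone from a finite list. On the boundary of such a cone, the path metric exceeds the ambient metric by at most a constant: move two points radially towards the apex until they are within distance one. Working in a larger ball, we see that all of the boundary of the chamber in a ball of radius $R$ belongs to one component. This proves (a).

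It follows that shortest paths in $H_j$ are quasigeodesics, with uniform constants, on segments of arbitrarily large length. By the local-to-global principle \cite{CDP} they are uniform quasigeodesics, which gives (b). Such a path from $o$ crosses $\prt B_R(o)$ on $\prt Q_j$, and the Morse lemma gives (c).
\end{proof}

\subsection{Combining the cells}

The next argument is a combination theorem of a standard kind (compare \cite{Git}). Let $\La'$ be generated by $\La_0,\dots,\La_{2p}$. Call the $\La'$--translates of the $H_j$ \emph{sheets}, and the translates of $o$ \emph{marked points}. Let $\mathcal H$ be the union of the sheets.

There is a uniform constant $C$ such that, for $i,j\ge1$, $x\in H_j$ and $\lambda\in\La_0$,
\begin{align*}
d(x,x')&\ge d(x,o)+d(o,x')-C&&\text{if }x'\in H_0,\\
d(x,x')&\ge d(x,o)+d(o,\lambda o)+d(\lambda o,x')-C&&\text{if }x'\in\lambda H_i\text{ and }(\lambda,i)\ne(1,j).
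\end{align*}
Indeed, by Lemma \ref{L:Piece}(c), the segment from $o$ to $x$ makes a definite angle with $H_0$. This gives the first inequality, and also the second when $d(o,\lambda o)$ exceeds a uniform constant. Otherwise, for large $N$, the element $\lambda$ lies in a fixed finite subset of $\La_W$. Then we use Lemma \ref{L:Piece}(c) and the disjointness of $\overline c_j$ and $\lambda\overline c_i$.

Consider the tree of the free product of the $\La_j$ in which the vertex of $\La_0$ is joined to each of the others. A reduced path in this tree gives a chain of sheets, alternately of type $H_0$ and not, joined at marked points. In an interior sheet that is not of type $H_0$, the two marked points differ by a conjugate of a nontrivial element of $\Ga_N$. So their distance tends to infinity with $N$. The two inequalities then show that the broken geodesic from a point of the first sheet, through the marked points, to a point of the last sheet is a uniform quasigeodesic. For large $N$ we conclude:
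\begin{itemize}
\item[(i)] The sheets form a locally finite family, and $\mathcal H$ is uniformly quasiconvex. The group $\La'$ acts cocompactly on $\mathcal H$, and so is convex cocompact.
\item[(ii)] If two sheets meet a ball of radius $R$, there is a marked point within a distance that depends only on $R$.
\item[(iii)] For fixed $R$ and large $N$, the only sheets that meet $B_R(o)$ are $H_0$ and sheets $\lambda H_j$ with $\lambda\in\La_W$.
\end{itemize}

The sum of the sheets is a cycle modulo $2$, so it bounds a set $P$, unique up to complement. By (iii) we may choose $P$ to agree, on larger and larger balls about $o$, with the sum modulo $2$ of the half-space $\{b_1>0\}$ and the cones $\lambda Q_j$, for $\lambda\in\La_W$ and $1\leq j\le2p$. The ideal trace of this sum is $A$. Each element of $\widehat\La=\innp{\La',\tau}$ preserves $P$ or exchanges it with its complement, and $\tau$ does the latter. Let $\La$ be the subgroup of $\La'$ that preserves $P$. It is normal of finite index in $\widehat\La$. Let $A_N^+$ and $A_N^-$ consist of the points of $S\smin\overline{\mathcal H}$ near which $\Hy$ lies in $P$ and in its complement, respectively.

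\begin{lemma}\label{L:Limits}
We have $A_N\to A$. If the distance from $\gamma_N^{-1}o$ to the set of marked points tends to infinity, then $\gamma_NA_N$ subconverges to a coherent datum.
\end{lemma}

\begin{proof}
Suppose that uniformly quasiconvex sets converge locally to a nonempty set. Then all their ideal accumulation points lie in the closure of that set. If instead they leave every compact set, then along a subsequence they accumulate at a single ideal point. So it is enough to know the local limit of $P$. In the first case this limit was described above. In the second case, by (ii) and Lemma \ref{L:Piece}(a), it is empty, a half-space or a convex polyhedral cone, or the complement of one of these.
\end{proof}

In particular $A_N^\pm\ne\emptyset$ for large $N$, so $\La$ has infinite index.

\begin{proof}[Proof of Theorem \ref{T:CC}]
Minimize perimeter among the subsets of $M_\infty$ that differ from $P/\La$ in a relatively compact set. The nearest point retraction to a compact convex neighbourhood of the convex core does not increase area and is homotopic to the identity. So minimizing sets exist, and they form a compact family. This family is closed under unions and intersections, so it has a smallest member $E$ and a largest member $F$.

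The same holds in a finite regular cover of $M_\infty$, where the smallest member is invariant under the deck group. It follows that the lifts of $E$ and $F$ still minimize in that cover. As $\La$ is residually finite, the lifts $E_N$ and $F_N$ to $\Hy$ are minimizers. They differ from $P$ only within a bounded distance of $\mathcal H$, so they are solutions of $A_N$. An element of $\widehat\La$ that exchanges $P$ with its complement exchanges $E_N$ with the complement of $F_N$. Hence $(E_N,F_N)$ is an odd pair, and its gap is $\widehat\La$--invariant.

Suppose that $E_N\ne F_N$ for infinitely many $N$, and choose peaks $x_N$. If they stay within a bounded distance of the marked points, we may take them bounded. By Lemmas \ref{L:Limits} and \ref{L:Limit}, this contradicts the stability of $A$. Otherwise Lemma \ref{L:Limits} and Theorem \ref{T:Regular} lead to a contradiction with Lemma \ref{L:NoPeak}.

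So $E=F$ for large $N$, which is (a). In particular $E_N$ is odd. It lies in $\mathcal U$ for large $N$, because $A_N\to A$ and $A$ is admissible. Theorem \ref{T:Cyl}(b) now gives (b).
\end{proof}

\section{Closed manifolds}

It remains to embed $\Sigma$ in a finite cover of $M_0$ without creating new competitors. By Theorem \ref{T:BHW}, there is a subgroup $\Ga'=\Delta\rtimes\La$ of finite index in $\Ga_0$. The group $\Delta$ is an infinite normal subgroup of a lattice, so it contains a free group of rank two. Put
\[ \Delta_j=\Delta\cap\Ga(j!),\qquad M_j=\Hy/\Delta_j\La. \]
The manifolds $M_j$ are oriented finite covers of $M_0$, with injectivity radius bounded below and volume tending to infinity. Since $\bigcap\Delta_j\La=\La$, each compact subset of $M_\infty$ embeds in $M_j$ for large $j$ \cite{Sco}.

\subsection{Small hypersurfaces bound small volumes}

The last step of the next proof is modelled on the use of infinite normal subgroups in the theory of cost \cite{Gab}.

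\begin{lemma}\label{L:Cuts}
For each $\alpha$ there is a $v$ with the following property. For large $j$, if $U\subset M_j$ has perimeter at most $\alpha$, then $U$ or its complement has volume at most $v$.
\end{lemma}

\begin{proof}
Here \emph{bounded} means bounded independently of $j$ and $U$. Tile $M_j$ by copies of a Dirichlet domain for $\Ga'$, indexed by $\Delta_j\La\backslash\Ga'$. Let $Y$ be the set of tiles more than half of which lies in $U$. By the relative isoperimetric inequality, $U$ differs from the union of these tiles by a bounded volume, and $|Y\gamma\,\triangle\,Y|$ is bounded for each $\gamma\in\Ga'$. We must show that $Y$ or its complement is bounded.

Fix $1\ne\delta\in\Delta$. Let $J<\Delta$ be generated by two free generators, by $\delta$, and by the elements $\gamma\delta\gamma^{-1}$, where $\gamma$ runs over a finite generating set of $\Ga'$. The stabilizer in $\Delta$ of every tile is $\Delta_j$. So each $J$--orbit is a Cayley graph of $J/(J\cap\Delta_j)$. For fixed $t$ and large $j$, its balls of radius $t$ have at least $3^t$ vertices.

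Let $Y_0$ be a nonempty subset of at most half of such a graph, and let $\rho$ be the least radius of a ball with at least $2|Y_0|$ vertices. Averaging over this ball, as in \cite{CSC}, gives $|\prt Y_0|\ge|Y_0|/2\rho$. If $\rho\ge4t$, then placing disjoint balls of radius $t$ along a geodesic gives $2|Y_0|\ge3^t\rho/4t$, and so $|\prt Y_0|\ge3^t/16t$. Taking $t$ large, we see that a bound on $|\prt Y_0|$ forces $\rho<4t$, and hence bounds $|Y_0|$.

Therefore $Y$ differs by a bounded set from a $J$--invariant set $Y'$. For each generator $\gamma$ of $\Ga'$, the set $Y'\gamma\,\triangle\,Y'$ is bounded and $\delta$--invariant. The lengths of the $\delta$--orbits tend to infinity with $j$, so this set is empty for large $j$. Thus $Y'$ is $\Ga'$--invariant, and is empty or everything.
\end{proof}

\subsection{The proofs of Theorems \ref{T:Main} and \ref{T:Iso}}

Let $|\Sigma|$ be the area of $\Sigma$, and let $v$ be given by Lemma \ref{L:Cuts} for $\alpha=3|\Sigma|$. Let $N_i$ be the closed $i$--neighbourhood of the convex core of $M_\infty$, and call $N_{i+1}\smin N_i$ the $i$th \emph{shell}. Choose $i_0$ so that $\Sigma$ lies in the interior of $N_{i_0}$, and so that for $i\ge i_0$ each component of the $i$th shell has volume greater than $2v$.

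By the monotonicity formula, a cycle of area at most $2|\Sigma|$ and mean curvature at most $n$ meets only boundedly many shells. So there is an $i_1$ such that any such cycle misses a shell with $i_0\le i<i_1$. We take $M=M_j$, with $j$ so large that Lemma \ref{L:Cuts} applies and $N_{i_1+1}$ embeds.

\begin{proof}[Proof of Theorem \ref{T:Main}]
Let $T$ minimize area in the class of $\Sigma$ in $H_{n-1}(M;\Z/2)$. Then $T+\Sigma=\prt U$ for a set $U$ of perimeter at most $2|\Sigma|$. By Lemma \ref{L:Cuts} we may assume that $\vol U\le v$. Choose a shell $N_{i+1}\smin N_i$ that misses $T$. The indicator of $U$ is constant on each component of this shell, and so vanishes there. Hence the part of $T$ in $N_i$ is the boundary of the set $E\,\triangle\,(U\cap N_i)$ in $M_\infty$. By Theorem \ref{T:CC}(a), this part has area at least $|\Sigma|$, with equality only if it is $\Sigma$. So $T=\Sigma$.

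Now orient $\Sigma$ as the boundary of $E$, and let $T$ be a homologous integral cycle of area at most $|\Sigma|$. Its reduction modulo $2$ is $\Sigma$. By the constancy theorem, $T=\Sigma-2\Sigma'$, where $\Sigma'$ is a union of components of $\Sigma$. As $H_{n-1}(M;\Z)$ is torsion-free, $\Sigma'$ is null-homologous. By the minimality of $\Sigma$ it is empty, and $T=\Sigma$. The assertion about the singular set is Theorem \ref{T:CC}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Iso}]
The class of $\Sigma$ modulo $2$ is nonzero, since its minimizer is nonempty. Cut two copies of $M$ along $\Sigma$ and glue them crosswise. This gives a connected double cover $\widehat M$, in which one copy $\Omega$ has half the volume and has perimeter $2|\Sigma|$. Let $\Omega'$ be an isoperimetric region of the same volume, so that its perimeter is at most $2|\Sigma|$.

The boundary of $\Omega'$ has constant mean curvature, of absolute value at most $n$ when $j$ is large. Otherwise the Heintze--Karcher inequality \cite{HK} would bound the volume of one side by a constant times $|\Sigma|$. That inequality applies because a point of $\prt\Omega'$ nearest to a point off it is regular. So the image of $\prt\Omega'$ in $M$ misses a shell $N_{i+1}\smin N_i$ with $i_0\le i<i_1$.

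Almost every point of $M$ has one lift in $\Omega$ and one outside. Let $U^+$ and $U^-$ be the sets of points for which the first and the second lift, respectively, lies in $\Omega'$. Each has perimeter at most $3|\Sigma|$, and their volumes add up to $\vol M$. By Lemma \ref{L:Cuts}, after replacing $\Omega$ by its complement if necessary, $\vol(\Omega'\,\triangle\,\Omega)\le2v$. Hence $\Omega'=\Omega$ over the shell.

Over $N_{i+1}$ the cover is trivial, because $\Sigma$ bounds $E$ there. In its two sheets, $\Omega$ is $E$ and the complement of $E$. By Theorem \ref{T:CC}(a), the perimeter of $\Omega'$ over $N_i$ is at least $2|\Sigma|$, with equality only if $\Omega'=\Omega$ there. Equality must hold, and then $\Omega'$ has no boundary elsewhere. So $\Omega'=\Omega$, whose boundary is the preimage of $\Sigma$.
\end{proof}

\section{Final comment}

The covers constructed here come from a virtual retraction, and we do not know whether they can be chosen to be congruence covers. Our argument also gives no bound on their degree. Arithmeticity was used to close up the cells and to apply Theorem \ref{T:BHW}. We leave open whether every closed hyperbolic manifold of dimension at least nine has a finite cover with a singular area-minimizing hypersurface.

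\end{document}
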